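\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[An explicit scattering bound for the resonant system]{Scattering with an explicit bound for the mass-critical, defocusing, infinite dimensional resonant Schr\"odinger system in $L^2_xl^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
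We prove that the defocusing cubic resonant Schr\"odinger system on $\R^2\times\Z$ is globally well-posed and scatters for all data of finite mass $M$. This removes the weight $\langle j\rangle$ from the theorem of Yang and Zhao. The scattering norm is at most $\exp((2+M)^C)$ for an absolute constant $C$. To our knowledge no explicit bound was known even for one component, that is, for the cubic equation on $\R^2$. The proof uses a long time bilinear estimate and an interaction Morawetz estimate at a frequency gap, and no concentration compactness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the Cauchy problem
\begin{equation}\label{sys}
i\partial_tu_j+\Delta u_j=\sum_{\mathcal R(j)}u_{j_1}\bar u_{j_2}u_{j_3},\qquad u_j(0)=u_{0,j},
\end{equation}
for $\vec u=\{u_j\}_{j\in\Z}$ with $u_j:\R\times\R^2\to\mathbb C$. Here $\mathcal R(j)$ consists of the integer triples with $j_1-j_2+j_3=j$ and $j_1^2-j_2^2+j_3^2=j^2$. These relations force $\{j_1,j_3\}=\{j_2,j\}$, so the right side of \eqref{sys} is $(2\sum_k|u_k|^2-|u_j|^2)u_j$. A solution with a single nonzero component solves
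\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^2u.
\end{equation}
The mass $\sum_j\|u_j\|_{L^2}^2$ is conserved, and it is invariant under the scaling $\vec u\mapsto\lambda\vec u(\lambda^2t,\lambda x)$. The system describes the large scale profiles of the cubic equation on the waveguide $\R^2\times\mathbb T$ \cite{CGYZ}. Its role there follows the scheme of Hani and Pausader \cite{HP}.

Scattering for \eqref{nls} in $L^2$ was proved by Killip, Tao and Visan \cite{KTV} for radial data and by Dodson \cite{D} in general. These proofs exclude a minimal counterexample. They bound the $L^4_{t,x}$ norm by a function of the mass, but give no information on its growth. Yang and Zhao \cite{YZ} adapted Dodson's method to \eqref{sys} and proved scattering in $L^2_xh^1$, where $\|\vec u\|_{h^s}^2=\sum_j\langle j\rangle^{2s}|u_j|^2$. The weight supplies compactness in $j$. Cheng, Guo, Hwang and Yoon \cite{CGHY} treated the focusing system below its threshold, again in $L^2_xh^1$, and the system indexed by $\Z^2$ is studied in \cite{YZ2}. Recently Wang \cite{W} found a direct proof of Dodson's theorem, based on a modified energy and the bilinear virial identity, and extended it to Hamiltonian systems with finitely many components. His main theorems do not state a bound in terms of the mass.

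In this paper we remove the weight and make the bound explicit.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every $\vec u_0\in L^2_xl^2$, of mass $M$, the problem \eqref{sys} has a unique global solution in $C_tL^2_xl^2\cap L^4_{t,x}l^2$, and
\begin{equation}\label{bound}
\|\vec u\|^4_{L^4_{t,x}l^2(\R\times\R^2\times\Z)}\le\exp\big((2+M)^C\big).
\end{equation}
The solution map is Lipschitz on bounded sets. If $s\ge0$ and $\vec u_0\in L^2_xh^s$, then $\|\vec u\|_{L^4_{t,x}h^s}\le\exp((2+M)^C)\|\vec u_0\|_{L^2_xh^s}$, and there are $\vec u^\pm\in L^2_xh^s$ with
\[
\lim_{t\to\pm\infty}\|\vec u(t)-e^{it\Delta}\vec u^\pm\|_{L^2_xh^s}=0 .
\]
\end{theorem}

The case $s=1$ contains \cite[Theorem 1.1]{YZ}. The case of one component is a quantitative form of Dodson's theorem.

\begin{remark}\label{sharp}
The range $s\ge0$ is optimal, because the solution map is discontinuous in the $L^2_xh^s$ topology for $s<0$. The left side of \eqref{bound} can be as large as $cM^{3/2}$ for $M\ge1$. Both facts are proved in Section \ref{sec6}. We have not determined the true growth rate, and in particular we do not know whether \eqref{bound} holds with a polynomial on the right.
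\end{remark}

To state the two ingredients of the proof we write \eqref{sys} as a linear equation, dropping the arrows from now on. Let $\mathcal Y=\mathbb C\oplus l^2$, with elements $W=(W_*,\{W_j\})$. For $f,g\in l^2$ and $W,Z\in\mathcal Y$ set
\[
\beta(f,g)=\Big(\sum_jf_j\bar g_j,\{f_j\bar g_j\}\Big),\quad Wf=\{(2W_*-W_j)f_j\},\quad W\bullet Z=2W_*Z_*-\sum_jW_jZ_j .
\]
Then $\langle Wf,g\rangle=W\bullet\beta(f,g)$ and $\beta(f,f)\bullet\beta(f,f)\ge0$, and \eqref{sys} reads
\[
(i\partial_t+\Delta)u=Vu,\qquad V=\beta(u,u).
\]
Let $\Pi_K$, $\Pi_{<H}$ and $\Pi_{\ge H}$ be the sharp projections to the spatial frequencies $K\le|k|<2K$, $|k|<H$ and $|k|\ge H$. The letters $K,H$ range over $2^\Z$. On a time interval $I$ put
\[
v_K(I)=\|\Pi_KV\|_{L^2_{t,x}},\quad \|Z\|_{(H)}=\||\nabla|^{1/2}\Pi_{<H}Z\|_{L^2_{t,x}},\quad \|Z\|_\D=\sup_{H\ge1}H^{-1/2}\|Z\|_{(H)} .
\]
Note that $\sum_Kv_K(I)^2\sim\|u\|_{L^4_{t,x}l^2(I)}^4$. We call a function \emph{smooth} if it has finitely many nonzero components and lies in $C^1(I;H^\infty)$.

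\begin{theorem}[Long time bilinear estimate]\label{linear}
There is an absolute constant $\eta_0\in(0,1)$ with the following property. Let $I\ni t_0$ be compact, and let $V$ be any real smooth $\mathcal Y$-valued potential with $\|V\|_\D\le\eta_0$. Then any two smooth solutions $f,g$ of $(i\partial_t+\Delta-V)f=0$ satisfy
\[
\|\beta(f,g)\|_\D\lesssim\|f(t_0)\|_{L^2_xl^2}\|g(t_0)\|_{L^2_xl^2}.
\]
\end{theorem}

Let $\mu_t$ be the measure $(2\pi)^{-2}\sum_j|\hat u_j(t,\xi)|^2d\xi$. Given $\delta$ and $\Lambda$, we say that $K$ is a \emph{gap at time $t$} if
\[
\mu_t\otimes\mu_t\{K/\Lambda<|\xi-\xi'|\le K\Lambda\}\le\delta .
\]

\begin{theorem}[Frequency localized interaction Morawetz estimate]\label{gap}
Let $M\ge2$ and $0<\eta\le\eta_0/2$. There are dyadic numbers $\delta^{-1},\Lambda\in[2,(M/\eta)^C]$ with the following property. Let $u$ be a smooth solution of \eqref{sys} with mass at most $M$, and let $I$ be compact. If $K_0$ is a gap at some time in $I$, and $v_K(I)\le\eta$ for all $K>K_0$, then
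\[
\sum_{K\le K_0}\frac K{K_0}\,v_K(I)^2\le\eta^2 .
\]
\end{theorem}

At a gap, $u$ consists of narrow, widely separated frequency clusters and a diffuse remainder. We evolve each piece linearly under the true potential $V$, which avoids the exponential loss of stability theory. Theorem \ref{linear} and its refinements show that the remainder is negligible, and that each cluster almost satisfies the energy and Morawetz identities. At any given time only polynomially many separated scales fail to be gaps, and a counting argument then gives \eqref{bound}.

Several ideas come from earlier work. The identity of Lemma \ref{identity} is a finite difference version of the bilinear virial identity of Planchon and Vega \cite{PV}; see also \cite{CKSTT,CGT}. Finite difference interaction identities were used for conservation laws in \cite{GP,GJO}. Interaction identities are a source of long time bilinear estimates in \cite{D,IT,SZ,W}. Our splitting of the clusters is a variant of Bourgain's high--low method \cite{B}, and the nested intervals of Section \ref{sec6} are modeled on \cite{B2,T}.

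Section \ref{sec2} reduces Theorem \ref{main} to smooth solutions and treats the intervals on which every $v_K$ is small. Section \ref{sec3} contains the interaction identity and the function spaces. Theorems \ref{linear} and \ref{gap} are proved in Sections \ref{sec4} and \ref{sec5}, and Section \ref{sec6} completes the proof of Theorem \ref{main}.

\medskip
\noindent{\bf Notation and Preliminaries.}
All implicit constants are absolute, and $C$ may change from line to line. The symbols $|\cdot|$ and $\langle\cdot,\cdot\rangle$ denote Hilbert space norms and inner products, linear in the first slot. We write $\|f\|$ for the $L^2_x$ norm and $\|Z\|_2$ for the $L^2_{t,x}(I\times\R^2)$ norm, and we omit $l^2$ from the notation. Set
\[
\tau_bf=f(\cdot+b),\quad D_b=\tau_b-1,\quad \tau_b^\xi=e^{-ib\cdot\xi}\tau_b,\quad D^\xi_b=\tau^\xi_b-1,\quad \sigma=\tfrac1{10}.
\]
Fix a smooth radial function $0\le\chi\le1$ that equals $1$ on $B(0,1)$ and $0$ outside $B(0,2)$. The multiplier with symbol $\chi((\cdot-\xi)/R)$ is $P^\xi_R$, and $P_R=P_R^0$. The sharp Fourier restriction to a set $A$ is $\Pi_A$.

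\section{Local theory and the refined Strichartz estimate}\label{sec2}

The scalar Strichartz estimate and Minkowski's inequality give
\begin{equation}\label{str}
\|f\|_{L^\infty_tL^2_x}+\|f\|_{L^4_{t,x}}\lesssim\|f(t_0)\|+\|(i\partial_t+\Delta)f\|_{L^{4/3}_{t,x}} .
\end{equation}
Data with finitely many nonzero components, all in $H^\infty$, have global smooth solutions. This follows from the subcritical $H^1$ theory \cite{Caz}, since $\|\nabla u\|^2+\frac12\int V\bullet V$ is conserved. Each $\|u_j(t)\|$ is conserved as well.

\begin{proposition}\label{reduce}
Theorem \ref{main} follows if, for every $M\ge2$, all smooth solutions of mass at most $M$ satisfy $\|u\|_{L^4_{t,x}}^4\le\exp(M^C)$.
\end{proposition}

\begin{proof}
The nonlinearity $F$ satisfies $|F(u)-F(u')|\lesssim(|u|^2+|u'|^2)|u-u'|$. Applying \eqref{str} on intervals where both $L^4$ norms are small, we see that two solutions with $L^4$ norms at most $A$ obey
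\[
\|u-u'\|_{L^\infty_tL^2_x\cap L^4_{t,x}}\lesssim_A\|u(0)-u'(0)\| .
\]
Truncating $u_0$ in $j$ and in frequency, we obtain existence, uniqueness, Lipschitz dependence and \eqref{bound}. Scattering in $L^2_xl^2$ follows from \eqref{str}.

Each $u_j$ has conserved norm and solves a linear equation with a real potential bounded by $2|u|^2$. Splitting $\R$ into $O(1+A^4)$ intervals gives $\|u_j\|_{L^4_{t,x}}^4\lesssim(1+A^4)\|u_{0,j}\|^4$. The $h^s$ bound now follows from Minkowski's inequality, and scattering in $L^2_xh^s$ from dominated convergence in $j$.
\end{proof}

We use the refined Strichartz estimate of Moyua, Vargas and Vega \cite{MVV}, in the form of \cite[Theorem 1.4 and Remark 1.5]{BV}. For some $\vartheta\in(0,1)$,
\begin{equation}\label{mvv}
\|e^{it\Delta}\psi\|_{L^4(\R\times\R^2)}\lesssim\|\psi\|^{1-\vartheta}\Big(\sup_c\frac1{s(c)}\int_c|\hat\psi|\Big)^\vartheta ,
\end{equation}
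where $c$ runs over squares and $s(c)$ is the side length. This extends to $l^2$-valued $\psi$. Indeed, let $\hat\Psi=|\hat\psi|$. The spacetime Fourier transform of $e^{it\Delta}\psi\otimes e^{it\Delta}\psi$ is an integral of $\hat\psi(\xi)\otimes\hat\psi(\xi')$ against a positive measure. Hence $\|e^{it\Delta}\psi\|_{L^4}\le\|e^{it\Delta}\Psi\|_{L^4}$ by Plancherel's theorem.

\begin{lemma}\label{quiet}
There is an absolute constant $C_0$ with the following property. If $M\ge2$, if $u$ is a smooth solution of mass at most $M$, and if $v_K(I)\le M^{-C_0}$ for all $K$, then $\|u\|_{L^4_{t,x}(I)}\le1$.
\end{lemma}

\begin{proof}
Suppose that $\|u\|_{L^4(I)}>1$. Choose $J\subset I$ with $\|u\|_{L^4(J)}=\epsilon_0$, a small absolute constant. We may assume $0\in J$. By \eqref{str}, $\|u-e^{it\Delta}u(0)\|_{L^4(J)}\le\epsilon_0/4$.

If $\|\psi\|^2\le M$ and $\|e^{it\Delta}\psi\|_{L^4}>\epsilon_0/4$, then \eqref{mvv} gives a square $c$ with $\int_c|\hat\psi|\ge\alpha s(c)$, where $\alpha=M^{-C}$. The set where $|\hat\psi|>CM/(\alpha s(c))$ contributes at most half of this integral. The rest of $c$ therefore carries mass $\gtrsim\alpha^2$. Removing such pieces from $\hat u(0)$ repeatedly, we find at most $M^C$ functions $\psi_n$ such that
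\[
\Big\|u-\sum_ne^{it\Delta}\psi_n\Big\|_{L^4(J)}\le\frac{\epsilon_0}2 ,
\]
where $\hat\psi_n$ is supported in a square of side $s_n$ and $|\hat\psi_n|\le M^C/s_n$. Put $\rho_n=|e^{it\Delta}\psi_n|^2$. Since $\epsilon_0^2=\||u|^2\|_{L^2(J)}\le\epsilon_0^2/2+\sum_n\||u|\rho_n^{1/2}\|_{L^2(J)}$, some $n$ has $\int_J\int|u|^2\rho_n\ge M^{-C}$.

The spacetime Fourier transform of $\rho_n$ at $(\tau,k)$ is a constant multiple of
\[
\int\delta_0(\tau+2k\cdot\xi)\,\langle\hat\psi_n(\xi+k/2),\hat\psi_n(\xi-k/2)\rangle\,d\xi .
\]
This is $O(M^C/(|k|s_n))$. It vanishes unless $|k|\le2s_n$ and $\tau$ lies in an interval of length $O(|k|s_n)$. Hence $\|\Pi_K\rho_n\|_2^2\le M^CK/s_n$, and
\[
M^{-C}\le\sum_{K\le2s_n}v_K(J)\|\Pi_K\rho_n\|_2\le M^C\sup_Kv_K(I).
\]
This is impossible if $C_0$ is large.
\end{proof}

\section{An interaction identity and bilinear estimates}\label{sec3}

In Sections \ref{sec3} and \ref{sec4} the interval $I$ is compact, and $f,g$ and all potentials are smooth. Given a unit vector $\omega$, we use the coordinates $y=x\cdot\omega$ and $z=x\cdot\omega^\perp$, with dual variables $k_1,k_2$. We regard $f(t,y,\cdot)$ as an element of $\mathcal K=L^2_zl^2$. With $G=(i\partial_t+\Delta)f$ and $a\in\R$, define
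\begin{gather*}
\gamma^a_f(t,y)=\int\langle\tau_{a\omega}f,f\rangle\,dz,\qquad \Gamma^a_f(t,y)=\int\sgn(y-y')\gamma_f^a(t,y')\,dy',\\
e^a_f(t,x)=-i\langle\tau_{a\omega}G,f\rangle+i\langle\tau_{a\omega}f,G\rangle,\qquad Q_{f,g}(t,y)=f(t,y,\cdot)\otimes\overline{g(t,y,\cdot)} .
\end{gather*}
The function $Q_{f,g}$ takes values in the Hilbert tensor product $\mathcal K\otimes\overline{\mathcal K}$.

\begin{lemma}\label{identity}
For $h>0$,
\begin{equation}\label{id}
\frac d{dt}\int_0^h\im\int\gamma_f^a\overline{\Gamma^a_g}\,dy\,da=2\int|D_hQ_{f,g}|^2dy+\int_0^h\im\int\big(e_f^a\overline{\Gamma_g^a}+e_g^a\overline{\Gamma^a_f}\big)\,dx\,da .
\end{equation}
\end{lemma}

\begin{proof}
The terms with $\partial_z^2$ cancel in $\partial_t\gamma^a_f$, and we get
\[
\partial_t\gamma^a_f=i\partial_y(2\partial_a-\partial_y)\gamma_f^a+\int e_f^a\,dz .
\]
Insert this in $\iint\sgn(y-y')\gamma_f^a(y)\overline{\gamma^a_g(y')}\,dy\,dy'$. The terms containing $e^a$ give the last integral in \eqref{id}. After an integration by parts, the other terms give
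\[
-2i\int\Big((2\partial_a-\partial_y)\gamma_f^a\,\overline{\gamma_g^a}+\gamma_f^a\,(2\partial_a-\partial_y)\overline{\gamma^a_g}\Big)dy=-4i\,\partial_a\int\gamma_f^a\overline{\gamma^a_g}\,dy .
\]
Now $\gamma_f^a\overline{\gamma_g^a}(y)=\langle Q_{f,g}(y+a),Q_{f,g}(y)\rangle$. Take imaginary parts and integrate in $a$.
\end{proof}

\begin{definition}\label{norms}
A \emph{weight} in the direction $\omega$ is a function $\Gamma(t,y)$ with
\[
|\Gamma|\le1,\qquad\|\partial_y\Gamma\|_{L^\infty_tL^1_y}\le1,\qquad\|D_h\partial_y\Gamma\|_{L^2_{t,y}}\le h^{1/2}\quad(0<h\le1).
\]
With suprema over $\omega\in S^1$, $0<h\le1$, $b\in\R^2$ and weights $\Gamma$ in the direction $\omega$, set
\begin{gather*}
B(f,g)=\sup_{\omega,h,b}h^{-1/2}\|D_hQ_{\tau_bf,g}\|_{L^2_{t,y}},\qquad \|Z\|_\B=\|Z\|_{L^\infty_tL^1_x}+\sup_{\omega,h}h^{-1/2}\|D_{h\omega}Z\|_{L^2_{t,y}L^1_z},\\
\E(f)=\sup_{\omega,h}\frac1h\int_0^h\sup_\Gamma\Big|\iint e_f^a\,\Gamma\,dx\,dt\Big|\,da,\qquad [f]^2=\|f\|_{L^\infty_tL^2_x}^2+\E(f),\\
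[f]_\xi=[f]+\sup_{0<|b|\le1}|b|^{-\sigma}[D_b^\xi f] .
\end{gather*}
\end{definition}

For smooth $f,g$ the quantities $B(f,g)$, $[f]$ and $[f]_\xi$ are finite; for the last two, note that $[f]\lesssim\|f\|_{L^\infty_tL^2_x}+\|G\|_{L^1_tL^2_x}$. All three are unchanged when $f$ or $g$ is translated or multiplied by a constant phase. The quantity $B$ is a seminorm in each argument. We never use a triangle inequality for $[\,\cdot\,]$. The class of weights is invariant under translation and conjugation, and it contains the indicator functions of time intervals.

We record three elementary facts. First, if $\mathfrak b$ is a bounded sesquilinear map from a Hilbert space to a Banach space, then
\begin{equation}\label{rank}
\|\mathfrak b(f_1,g_1)-\mathfrak b(f_2,g_2)\|\le\sqrt2\,\|\mathfrak b\|\,|f_1\otimes\bar g_1-f_2\otimes\bar g_2| .
\end{equation}
This follows from the singular value decomposition of a tensor of rank two. Applied to $\beta:\mathcal K\times\mathcal K\to L^1_z\mathcal Y$, it gives
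\begin{equation}\label{rank2}
\|D_{h\omega}\beta(f,g)\|_{L^2_{t,y}L^1_z}\le2\|D_hQ_{f,g}\|_{L^2_{t,y}} .
\end{equation}
Second, the restriction of $\hat Z$ to the line $\R\omega$ is the Fourier transform of $\int Z\,dz$. Plancherel's theorem and polar coordinates therefore give
\begin{equation}\label{slice}
\|Z\|_{(H)}^2\lesssim H^2\int_{S^1}\|D_{\omega/H}Z\|^2_{L^2_{t,y}L^1_z}\,d\omega,\qquad\text{so that}\qquad\|Z\|_\D\lesssim\|Z\|_\B .
\end{equation}
Third, the average of $|e^{ihk_1}-1|^2$ over $0<h<1/R$ is $\gtrsim1$ when $|k_1|\ge R$. Using this for each fixed $k_2$, we get
\begin{equation}\label{strip}
\|\Pi_{\{|k_1|\ge R,\ |k_2|\le R'\}}Z\|_2\lesssim(R'/R)^{1/2}\|Z\|_\B\qquad(R\ge1).
\end{equation}

\begin{proposition}\label{bil}
We have $B(f,g)+\|\beta(f,g)\|_\B\lesssim[f][g]$. Moreover, $\Gamma_f^a/(C[f]^2)$ is a weight for every $a$.
\end{proposition}

\begin{proof}
Put $A_f=\|f\|^2_{L^\infty_tL^2_x}+B(f,f)$. Since $\partial_y\Gamma^a_f=2\gamma_f^a$, \eqref{rank2} shows that $\Gamma_f^a/(CA_f)$ is a weight. Integrating \eqref{id} for the pair $(\tau_bf,g)$ over $I$ and dividing by $h$, we get
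\[
B(f,g)^2\lesssim[f]^2[g]^2+\E(f)A_g+\E(g)A_f .
\]
The case $f=g$ gives $A_f\lesssim[f]^2$. The general case and the bound for $\beta(f,g)$ follow.
\end{proof}

\begin{lemma}\label{product}
Let $\Gamma$ be a weight and $\nu(t)=\|\Gamma(t)\|_{L^\infty}$. Then $\|\nu^{-1/2}Z\Gamma\|_\D\lesssim\|Z\|_\B$, with the convention $0/0=0$. In particular, $\|Z\Gamma\|_\D\lesssim\|Z\|_\B$.
\end{lemma}

\begin{proof}
Let $\|Z\|_\B=1$ and $H\ge1$. Put $Z'=P_{2H}Z$, $\Gamma'=P_{8H}\Gamma$ and $Z''=\Pi_{\{|k_2|<H\}}(Z-Z')$. Since $\Gamma$ does not depend on $z$,
\[
\Pi_{<H}(Z\Gamma)=\Pi_{<H}(Z'\Gamma')+\Pi_{<H}(Z''\Gamma).
\]
The function $Z''$ has frequencies $|k_1|\ge H$, so $\|Z''\|_2\lesssim1$ by \eqref{strip}. Hence $\|\nu^{-1/2}Z''\Gamma\|_{(H)}\lesssim H^{1/2}$.

For the other term fix $t$. The formula $\|F\|_{\dot H^{1/2}}^2\sim\int\|D_bF\|^2|b|^{-3}db$ and the bound $|D_b\Gamma'|\lesssim\min(\nu,|b|\|\partial_y\Gamma'\|_{L^\infty})$ give
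\[
\|Z'\Gamma'\|^2_{\dot H^{1/2}}\lesssim\nu^2\|Z'\|^2_{\dot H^{1/2}}+\nu\|\partial_y\Gamma'\|_{L^\infty}\|Z'\|^2 .
\]
Both $\partial_y\Gamma'$ and $Z'$ are bounded in $L^1$. Splitting their Fourier integrals at the optimal radius gives $\|\partial_y\Gamma'\|_{L^\infty}\lesssim\|\partial_y^2\Gamma'\|_{L^2_y}^{2/3}$ and $\|Z'\|^2\lesssim\|Z'\|_{\dot H^{1/2}}^{4/3}$. Therefore
\[
\nu^{-1}\|Z'\Gamma'\|^2_{\dot H^{1/2}}\lesssim\|Z'\|^2_{\dot H^{1/2}}+\|\partial_y^2\Gamma'\|^2_{L^2_y}.
\]
The time integral of the right side is $O(H)$, by \eqref{slice} and the definition of a weight with $h=1/(16H)$.
\end{proof}

Averaging over translations produces decay at high frequencies.

\begin{lemma}\label{decay}
Let $K\ge1$, $0<\lambda\le1$ and $\theta\in S^1$. With the supremum taken over weights in all directions,
\begin{equation}\label{dec1}
\frac1\lambda\int_0^\lambda\sup_\Gamma\|\Pi_K(\beta(\tau_{a\theta}f,g)\Gamma)\|_2\,da\lesssim\min\big(1,(\lambda K)^{-1/8}\big)[f][g].
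\end{equation}
Moreover, for every weight $\Gamma$ and every $\xi$,
\begin{equation}\label{dec2}
\|\Pi_K(\beta(f,g)\Gamma)\|_2\lesssim K^{-\sigma}[f]_\xi[g].
\end{equation}
\end{lemma}

\begin{proof}
Let $[f]=[g]=1$ and $Z^a=\beta(\tau_{a\theta}f,g)$. By Lemma \ref{product} we may assume $\lambda K\ge64$. Put $R=(K/\lambda)^{1/2}\le K/8$. Only $(1-P_{K/4})\Gamma$ contributes to $\Pi_K(\Gamma P_RZ^a)$, and its $L^2_{t,y}$ norm is $O(K^{-3/2})$. Also $\|P_RZ^a\|_{L^\infty_{t,y}L^2_z}\lesssim R^{3/2}$. Thus
\[
\|\Pi_K(Z^a\Gamma)\|_2\lesssim(\lambda K)^{-3/4}+\|\Pi_{\{|k|\ge R\}}Z^a\|_2 .
\]
The last term does not involve $\Gamma$. To estimate it, choose coordinates with $\theta=e_1$ and let $R'=(R/\lambda)^{1/2}$, so that $1\le R'\le R/2$. By \eqref{strip}, the frequencies $|k_2|\le R'$ contribute $O((\lambda R)^{-1/4})$. For the others, apply \eqref{rank} pointwise with values in $l^2$. For $0<h\le1$ it gives
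\[
\int_\R\|D_{he_2}Z^a\|_2^2\,da\lesssim\|D_hQ_{f,g}\|^2_{L^2_{t,x_2}}\lesssim h ,
\]
where $Q_{f,g}$ is formed in the direction $e_2$. Averaging over $h<1/R'$, we get
\[
\frac1\lambda\int_0^\lambda\|\Pi_{\{|k_2|\ge R'\}}Z^a\|_2^2\,da\lesssim(\lambda R')^{-1}=(\lambda R)^{-1/2}.
\]
Since $\lambda R=(\lambda K)^{1/2}$, this proves \eqref{dec1}.

Now let $A_\lambda=\lambda^{-1}\int_0^\lambda\tau^\xi_{ae_1}\,da$. Then $A_{2\lambda}=A_\lambda(1+\frac12D^\xi_{\lambda e_1})$, so
\[
f=A_1f-\frac12\sum_{\lambda=1/2,1/4,\dots}A_\lambda D^\xi_{\lambda e_1}f .
\]
Apply \eqref{dec1} to each term. Because $\sigma<1/8$, we have $\sum_\lambda\lambda^\sigma\min(1,(\lambda K)^{-1/8})\lesssim K^{-\sigma}$, and \eqref{dec2} follows.
\end{proof}

The quantity $[f]_\xi$ measures concentration near the frequency $\xi$. For $R\ge1$,
\begin{gather}
\|\Pi_{B(\xi,R)^c}f(t)\|\lesssim R^{-\sigma}[f]_\xi,\label{tail}\\
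\|\beta(f,g)-\beta(P_R^\xi f,P_R^\xi g)\|_\B\lesssim R^{-\sigma}[f]_\xi[g]_\xi .\label{trunc}
\end{gather}
For \eqref{tail}, average $\|D^\xi_bf(t)\|^2$ over $|b|\le1/R$. For \eqref{trunc}, write $P_R^\xi=\int\varphi_R(b)\tau_b^\xi\,db$ and $P^\xi_R-1=\int\varphi_R(b)D^\xi_b\,db$, where $\varphi_R$ is the kernel of $P_R$. Then use Minkowski's inequality and Proposition \ref{bil}.

\section{Long time bilinear estimate}\label{sec4}

Throughout this section $V$ is a real potential with $\|V\|_\D\le\eta_0$, where $\eta_0$ is a small absolute constant. Forcing terms are measured by
\[
\|W\|_{\N_s}=\||\nabla|^{-1/2}\Pi_{<1}W\|_2+\sum_{K\ge1}K^{-s}\|\Pi_KW\|_2,\qquad s\in\{0,\sigma\}.
\]

\begin{proposition}\label{forced}
If $(i\partial_t+\Delta-V)f=\sum_nW_ng_n$, a finite sum, then for $t_0\in I$ and any $\xi$,
\[
[f]\lesssim\|f(t_0)\|+\sum_n\min\big(\|W_n\|_{\N_0}[g_n],\ \|W_n\|_{\N_\sigma}[g_n]_\xi\big).
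\]
\end{proposition}

\begin{proof}
Since $V$ is real, its contribution to $e_f^a$ is $-iD_{a\omega}V\bullet Z^a$, where $Z^a=\beta(\tau_{a\omega}f,f)$. For $0\le a\le h\le1$ and $H\ge1$, Lemma \ref{product} gives
\begin{equation}\label{low}
\Big|\iint D_{a\omega}\Pi_{<H}V\bullet Z^a\Gamma\Big|\lesssim h\|\nu^{1/2}V\|_{(H)}\|\nu^{-1/2}Z^a\Gamma\|_{(H)}\lesssim hH^{1/2}\|\nu^{1/2}V\|_{(H)}[f]^2 .
\end{equation}
For $\Pi_{\ge H}V$ we treat the two terms of $D_{a\omega}$ separately. In the translated term we change variables, which replaces $Z^a$ by $\overline{Z^{-a}}$ and translates $\Gamma$. We have $\|\Pi_KV\|_2\lesssim\eta_0$ for $K\ge1$, so \eqref{dec1} gives
\begin{equation}\label{high}
\frac1h\int_0^h\sup_\Gamma\Big|\iint D_{a\omega}\Pi_{\ge H}V\bullet Z^a\Gamma\Big|\,da\lesssim\eta_0(hH)^{-1/8}[f]^2 .
\end{equation}
Taking $H\sim1/h$, we see that $V$ contributes $O(\eta_0[f]^2)$ to $\E(f)$.

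Let $S$ denote the sum in the statement. After a translation or a conjugation, each contribution of $W_ng_n$ to $\iint e_f^a\Gamma$ has the form $\iint W_n\bullet\beta(g_n,\tau_bf)\Gamma$. By Lemma \ref{product} and \eqref{dec2}, these add up to $O(S[f])$. The case $a=0$, with $\Gamma$ the indicator of a time interval, gives $\|f(t)\|^2\le\|f(t_0)\|^2+CS[f]$. Altogether
\[
[f]^2\lesssim\|f(t_0)\|^2+\eta_0[f]^2+S[f],
\]
which gives the claim when $\eta_0$ is small.
\end{proof}

Theorem \ref{linear} follows from Propositions \ref{bil} and \ref{forced} together with \eqref{slice}. We need three further consequences.

\begin{corollary}\label{narrow}
Let $(i\partial_t+\Delta-V)f=Wg$ and $R\ge1$. If $\hat f(t_0)$ is supported in $B(\xi,R)$ and $\hat W$ is supported in $|k|\le2R$, then
\[
[f]_\xi\lesssim R^\sigma\big(\|f(t_0)\|+\|W\|_{\N_0}[g]_\xi\big).
\]
\end{corollary}

\begin{proof}
We have
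\[
(i\partial_t+\Delta-V)D_b^\xi f=(D_bV)\tau_b^\xi f+(D_bW)\tau_b^\xi g+WD^\xi_bg .
\]
For $|b|\le1$, $\|D_bV\|_{\N_\sigma}\lesssim\eta_0|b|^\sigma$. Also $\|D_bW\|_{\N_0}\lesssim(R|b|)^\sigma\|W\|_{\N_0}$ and $\|D_b^\xi f(t_0)\|\lesssim(R|b|)^\sigma\|f(t_0)\|$. Apply Proposition \ref{forced} to $f$ and to $D^\xi_bf$, and absorb the term $C\eta_0[f]_\xi$.
\end{proof}

\begin{lemma}\label{separate}
Let $I=[t_0,T]$, and let $f,g$ solve $(i\partial_t+\Delta-V)f=0$. If $\hat f(t_0)$ is supported in $B(\xi,1)$, then for $H,R\ge1$,
\[
\|\beta(f,g)\|_{(H)}\lesssim H\|f(t_0)\|\big(\|\Pi_{B(\xi,R)}g(t_0)\|+R^{-\sigma}\|g(t_0)\|\big).
\]
\end{lemma}

\begin{proof}
By duality it suffices to bound $\iint W\bullet\beta(f,g)$ for smooth $W$ with frequencies $|k|<H$ and $\||\nabla|^{-1/2}W\|_2\le1$. For such $W$ we have $\|W\|_{\N_0}\lesssim H^{1/2}$. Solve $(i\partial_t+\Delta-V)p=Wf$ with $p(T)=0$. Corollary \ref{narrow}, used for $f$ and then for $p$, gives $[p]_\xi\lesssim H\|f(t_0)\|$. Differentiating $\int\langle p,g\rangle dx$ in time, we find
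\[
\Big|\iint W\bullet\beta(f,g)\Big|=\Big|\int\langle p(t_0),g(t_0)\rangle\,dx\Big| .
\]
Split the frequencies into $B(\xi,R)$ and its complement, and apply \eqref{tail} to $p$.
\end{proof}

\begin{lemma}\label{dust}
Let $(i\partial_t+\Delta-V)r=0$ and $\|r(t_0)\|^2\le M$. Let $H\ge1$ and $0<\epsilon<1$. If $\|\Pi_Ar(t_0)\|^2\le\epsilon M$ for every ball $A$ of radius $H\epsilon^{-6}$, then
\[
\|\beta(r,r)\|_{(H)}\lesssim H^{1/2}M\epsilon^{1/288}.
\]
\end{lemma}

\begin{proof}
By homogeneity let $M=1$, so that $[r]\lesssim1$. Put $h=1/H$, and let $\mathbb E$ denote the average over $\omega\in S^1$ and $a\in[0,h]$.

Fix $t\in I$. Take a unit vector $\psi$ with Fourier support in $B(\xi,H/\epsilon)$, and evolve it from time $t$ to time $t_0$. By Corollary \ref{narrow} and \eqref{tail}, the result has norm $O(\epsilon^{5\sigma})=O(\epsilon^{1/2})$ outside $B(\xi,H\epsilon^{-6})$. The flow is unitary, so $r(t)$ has mass $O(\epsilon)$ in every frequency ball of radius $H/\epsilon$. Let $\mu$ be the frequency distribution of the mass of $r(t)$, and set
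\[
\Phi(\omega)=\frac1{h^2}\int_0^h\!\!\int_0^h|\langle\tau_{a\omega}r,\tau_{a'\omega}r\rangle_{L^2}|^2\,da\,da'\le\iint\min\Big(1,\frac{2H}{|\omega\cdot(\xi-\xi')|}\Big)^2d\mu\,d\mu .
\]
Then $\mathbb E\Phi\lesssim\iint\min(1,H/|\xi-\xi'|)\,d\mu\,d\mu\lesssim\epsilon$. The operator $h^{-1}\int_0^h\langle\cdot,\tau_{a\omega}r\rangle_{L^2}\,\tau_{a\omega}r\,da$ has Hilbert--Schmidt norm $\Phi(\omega)^{1/2}$. Hence
\begin{equation}\label{gram}
\frac1h\int_0^h|\langle\tau_{a\omega}r,\psi\rangle_{L^2}|^2\,da\le\Phi(\omega)^{1/2}\|\psi\|^2\qquad\text{for all }\psi\in L^2.
\end{equation}
Now $\Gamma^a_r(y)=\langle\tau_{a\omega}r,\psi_y\rangle_{L^2}$ with $\psi_y=\sgn(y-x\cdot\omega)r$. For any integer $n\ge1$, divide the $y$-axis into $n$ intervals that carry equal shares of the mass of $r(t)$, and pick a point $y_i$ in each. Every $\psi_y$ is then within $2n^{-1/2}$ of some $\psi_{y_i}$. Thus \eqref{gram}, with $n\sim\epsilon^{-1/4}$, gives
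\begin{equation}\label{smallw}
\mathbb E\|\Gamma_r^a(t)\|_{L^\infty}^2\lesssim n\epsilon^{1/2}+n^{-1}\lesssim\epsilon^{1/4}\qquad\text{for each }t\in I.
\end{equation}

Integrate \eqref{id} over $I$ with $f=g=r$, divide by $h$, and average in $\omega$. The boundary terms are $O(\epsilon^{1/8})$ by \eqref{smallw}. In the error term we split $V$ at a frequency $H'\ge H$, and we use \eqref{low} and \eqref{high} with the weight $\overline{\Gamma^a_r}/C$. By \eqref{smallw} and Fubini's theorem, $\mathbb E\|\nu^{1/2}V\|^2_{(H')}\lesssim\epsilon^{1/8}H'$. Therefore
\[
\frac1h\int_{S^1}\|D_hQ_{r,r}\|^2_{L^2_{t,y}}\,d\omega\lesssim\epsilon^{1/8}+\frac{H'}H\epsilon^{1/16}+\Big(\frac H{H'}\Big)^{1/8}.
\]
For $H'/H\sim\epsilon^{-1/18}$ the right side is $O(\epsilon^{1/144})$. Now apply \eqref{rank2} and \eqref{slice}.
\end{proof}

\section{Frequency localized interaction Morawetz estimate}\label{sec5}

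In this section we prove Theorem \ref{gap}. Let $C_1$ be a large absolute constant. Let $N$ be the least dyadic number that is at least $(C_1M^7/\eta)^{20}$, and set
\[
H=N^{20},\qquad\delta=N^{-20000},\qquad\Lambda=\delta^{-5}.
\]
By scaling we may assume $K_0=1$. Let $t_0\in I$ be a time at which $1$ is a gap. Since $\sum_{K\le1}Kv_K^2\le\|V\|_{(2)}^2$, it suffices to prove $\|V\|_{(2)}\le\eta/2$ on each side of $t_0$. By time reversal and continuity, we only need to prove this on an interval $I=[t_0,T]$ on which $\|V\|_{(2)}\le\eta$. On such an interval $\|V\|_\D\le2\eta\le\eta_0$, so Section \ref{sec4} applies both to $V$ and to $P_NV$.

\subsection*{Step 1. Clusters}
Let $\mu=\mu_{t_0}$ and $\kappa=\delta^{1/2}$. Call $\xi$ heavy if $\mu(B(\xi,1/\Lambda))\ge\kappa$. Choose a maximal family of heavy points $\xi_\ell$ at mutual distances at least $\Lambda/2$. There are at most $M/\kappa$ of them. Put
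\[
\phi_\ell=\Pi_{B(\xi_\ell,2/\Lambda)}u(t_0),\qquad m_\ell=\|\phi_\ell\|^2,\qquad d_\ell=\mu\big(B(\xi_\ell,3\Lambda/4)\setminus B(\xi_\ell,2/\Lambda)\big).
\]
Then $\sum m_\ell\le M$. The gap condition gives $\sum\kappa d_\ell\le\delta$, that is, $\sum d_\ell\le\kappa$.

Let $u_\ell$ solve $(i\partial_t+\Delta-V)u_\ell=0$ with $u_\ell(t_0)=\phi_\ell$, and let $r=u-\sum u_\ell$. (In this section the subscript $\ell$ labels clusters, not components.) The function $r(t_0)$ has mass at most $\kappa$ in every frequency ball $B(\xi,1/\Lambda)$. This is clear if $\xi$ is not heavy, and otherwise the ball lies in some $B(\xi_\ell,3\Lambda/4)$. By the gap condition, the mass of $r(t_0)$ in any ball of radius $\Lambda/2$ is therefore at most $(\delta+M\kappa)^{1/2}\le M\delta^{1/4}$.

Now write
\[
V-\sum_\ell\beta(u_\ell,u_\ell)=\beta(r,r)+\sum_\ell\big(\beta(u_\ell,u-u_\ell)+\beta(r,u_\ell)\big).
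\]
Apply Lemma \ref{dust} with $\epsilon=\delta^{1/4}$ to the first term, and Lemma \ref{separate} with $R=3\Lambda/4$ to the others. Since $\Lambda^{-\sigma}=\delta^{1/2}$,
\begin{equation}\label{diag}
\begin{split}
\Big\|V-\sum_\ell\beta(u_\ell,u_\ell)\Big\|_{(H)}&\lesssim H^{1/2}M\delta^{1/1152}+H\sum_\ell m_\ell^{1/2}\big(d_\ell^{1/2}+\delta^{1/2}M^{1/2}\big)\\
&\lesssim H^{1/2}M\delta^{1/1152}+HM^{3/2}\delta^{1/4}\lesssim N^{-2}.
\end{split}
\end{equation}

\subsection*{Step 2. Truncating the potential}
Let $f_\ell$ solve $(i\partial_t+\Delta-P_NV)f_\ell=0$ with $f_\ell(t_0)=\phi_\ell$. Put
\[
g_\ell=(\nabla-i\xi_\ell)f_\ell,\qquad w_\ell=u_\ell-f_\ell,\qquad\beta_\ell=\beta(f_\ell,f_\ell),\qquad E=V-\sum_\ell\beta_\ell .
\]
Estimates for $g_\ell$ refer to each of its two directional parts. We have
\[
(i\partial_t+\Delta-P_NV)g_\ell=(\nabla P_NV)f_\ell,\qquad(i\partial_t+\Delta-V)w_\ell=(V-P_NV)f_\ell .
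\]
Define
\[
X=1+\sum_{1\le K\le N}K^{1-\sigma}v_K,\qquad Y=N^{-2}+\sum_{K\ge N}K^{-\sigma}v_K .
\]
Both are finite because $v_K\lesssim1$ for $K\ge1$. Corollary \ref{narrow} and Proposition \ref{forced} give
\begin{equation}\label{sizes}
[u_\ell]_{\xi_\ell}+[f_\ell]_{\xi_\ell}\lesssim m_\ell^{1/2},\quad[g_\ell]\lesssim Xm_\ell^{1/2},\quad[w_\ell]\lesssim Ym_\ell^{1/2},\quad[g_\ell]_{\xi_\ell}\lesssim N^2m_\ell^{1/2}.
\end{equation}
Next we use the identities
\[
\nabla\beta_\ell=\beta(g_\ell,f_\ell)+\beta(f_\ell,g_\ell),\qquad\beta(u_\ell,u_\ell)-\beta_\ell=\beta(u_\ell,w_\ell)+\beta(w_\ell,f_\ell).
\]
By \eqref{dec2}, the first one gives
\begin{equation}\label{betak}
\|\Pi_K\beta_\ell\|_2\lesssim K^{-1-\sigma}Xm_\ell\qquad(K\ge1).
\end{equation}
The second one, with \eqref{dec2}, \eqref{diag} and \eqref{betak}, gives
\begin{equation}\label{vk}
v_K\lesssim N^{-2}+MK^{-\sigma}(K^{-1}X+Y)\qquad(1\le K<H).
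\end{equation}
Insert \eqref{vk} in the definition of $Y$, using $v_K\lesssim1$ for $K\ge H$ and $H^{-\sigma}=N^{-2}$. We obtain $Y\lesssim N^{-2}+MN^{-1-2\sigma}X+MN^{-2\sigma}Y$, and hence $Y\lesssim MN^{-1-2\sigma}X$. In the definition of $X$ we use $v_K\lesssim1$ for $K\le K_1$ and \eqref{vk} for $K>K_1$. This gives
\[
X\lesssim K_1+MK_1^{-2\sigma}X+MN^{1-2\sigma}Y\lesssim K_1+\big(MK_1^{-2\sigma}+M^2N^{-4\sigma}\big)X .
\]
Take $K_1$ to be a large absolute multiple of $M^5$. Then
\begin{equation}\label{XY}
X\lesssim M^5,\qquad Y\lesssim M^6N^{-1-2\sigma}.
\end{equation}
Finally, \eqref{diag}, \eqref{sizes} and Proposition \ref{bil} give
\begin{equation}\label{Eb}
\|E\|_{(H')}\lesssim N^{-2}+(H')^{1/2}MY\lesssim(H')^{1/2}M^7N^{-1-2\sigma}\qquad(1\le H'\le H).
\end{equation}

\subsection*{Step 3. Each cluster almost solves the nonlinear equation}
Let $q$ be $f_\ell$ or one of the two parts of $g_\ell$. Let $\Gamma$ be a weight and $\partial$ a unit directional derivative. We claim that
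\begin{equation}\label{error}
\Big|\iint\partial(P_NV-\beta_\ell)\bullet\beta(q,f_\ell)\Gamma\,dx\,dt\Big|\lesssim M^{12}N^{-2\sigma}m_\ell .
\end{equation}
Write $Z=\beta(q,f_\ell)\Gamma$ and
\[
P_NV-\beta_\ell=P_NE-(1-P_N)\beta_\ell+\sum_{\ell'\ne\ell}P_N\beta_{\ell'} .
\]
By \eqref{Eb} and Lemma \ref{product}, the first term contributes
\[
\lesssim\|E\|_{(2N)}\|Z\|_{(2N)}\lesssim M^7N^{-2\sigma}Xm_\ell .
\]
By \eqref{betak} and \eqref{dec2}, the second contributes
\[
\lesssim\sum_{K\ge N}K\|\Pi_K\beta_\ell\|_2\|\Pi_KZ\|_2\lesssim N^{-2\sigma}X^2m_\ell^2 .
\]
Both bounds are acceptable by \eqref{XY}.

Now fix $\ell'\ne\ell$ and let $R=\Lambda^{1/2}$. Replace $f_{\ell'}$, $f_\ell$ and $q$ by $\tilde f_{\ell'}=P_R^{\xi_{\ell'}}f_{\ell'}$, $\tilde f_\ell=P_R^{\xi_\ell}f_\ell$ and $\tilde q=P_R^{\xi_\ell}q$. By \eqref{trunc}, \eqref{sizes} and Lemma \ref{product}, this changes $\iint\partial P_N\beta_{\ell'}\bullet Z$ by $O(N^3R^{-\sigma}m_\ell m_{\ell'})$. The kernel of $\partial P_N$ has $L^1$ norm $O(N)$, so the new integral is
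\[
\lesssim N\sup_b\big\||\tau_b\tilde f_{\ell'}|\,|\tilde q|\big\|_2\,\big\||\tau_b\tilde f_{\ell'}|\,|\tilde f_\ell|\big\|_2 .
\]
Let $\omega$ point along $\xi_{\ell'}-\xi_\ell$, and let $d=|\xi_{\ell'}-\xi_\ell|\ge\Lambda/2$. The function $Q=Q_{\tau_b\tilde f_{\ell'},\tilde q}$ has $y$-frequencies within $4R$ of $d$. Bernstein's inequality in $z$ and Plancherel's theorem in $y$ give
\[
\big\||\tau_b\tilde f_{\ell'}|\,|\tilde q|\big\|_2^2\lesssim R\|Q\|^2_{L^2_{t,y}}\lesssim R\|D_{\pi/d}Q\|^2_{L^2_{t,y}}\lesssim\frac R\Lambda B(f_{\ell'},q)^2 .
\]
The same bound holds with $f_\ell$ in place of $q$. Since $R/\Lambda\le R^{-\sigma}=\delta^{1/4}$, the clusters $\ell'\ne\ell$ contribute $O(MN^3\delta^{1/4}m_\ell)$ in total. This proves \eqref{error}.

\subsection*{Step 4. Energy and Morawetz identities}
We drop the index $\ell$ from $f,g,m$ and $\xi$. The equation for $f$ gives $\partial_t\beta_\ell=-2\operatorname{div}(\im\beta(g,f)+\xi\beta_\ell)$. The equation for $g$ gives $\frac d{dt}\|g\|^2=-2\int\nabla P_NV\bullet\im\beta(g,f)$, with a sum over the two directions. Hence
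\[
\frac d{dt}\Big(\|g\|^2+\frac12\int\beta_\ell\bullet\beta_\ell\Big)=-2\int\nabla(P_NV-\beta_\ell)\bullet\im\beta(g,f).
\]
At time $t_0$ the quantity in parentheses is $O(\Lambda^{-2}Mm)$, by Bernstein's inequality. Since $\beta_\ell\bullet\beta_\ell\ge0$, \eqref{error} yields
\begin{equation}\label{energy}
\sup_{t\in I}\|g(t)\|^2\lesssim M^{12}N^{-2\sigma}m .
\end{equation}

Next take both functions in \eqref{id} equal to $f$, divide by $h^2$ and let $h\to0$. This gives the identity of Planchon and Vega,
\[
\frac d{dt}\int\im\langle\partial_yf,f\rangle\,\Gamma_f^0\,dx=2\int|\partial_yQ_{f,f}|^2\,dy-\int(\partial_yP_NV)\bullet\beta_\ell\,\Gamma^0_f\,dx .
\]
On the left we may replace $\partial_yf$ by $\omega\cdot g$, because $\int\gamma_f^0\Gamma^0_f\,dy=0$. The quantity being differentiated is thus at most $m^{3/2}\|g\|$ in absolute value. On the right,
\[
-\int(\partial_y\beta_\ell)\bullet\beta_\ell\,\Gamma_f^0\,dx=\int\beta_\ell\bullet\beta_\ell\,\gamma^0_f\,dx\ge0 .
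\]
The remaining part of the last integral is controlled by \eqref{error}, since $\Gamma^0_f/(Cm)$ is a weight. Together with \eqref{energy} this gives, for every $\omega$,
\[
\|\partial_yQ_{f,f}\|^2_{L^2_{t,y}}\lesssim M^{12}N^{-\sigma}m^2 .
\]
By \eqref{rank2} and \eqref{slice}, $\|\beta_\ell\|_{(2)}\lesssim M^6N^{-\sigma/2}m_\ell$. Summing in $\ell$ and using \eqref{Eb}, we conclude that
\[
\|V\|_{(2)}\lesssim M^7N^{-1/20}\le\eta/C_1 .
\]
For large $C_1$ this gives $\|V\|_{(2)}\le\eta/2$, and Theorem \ref{gap} is proved.\qed

\section{Completion of the proof of Theorem \ref{main}}\label{sec6}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be a smooth solution of mass at most $M$, where $M\ge2$. Put $\eta=M^{-C_0}$, with $C_0$ as in Lemma \ref{quiet} and so large that $\eta\le\eta_0/2$. Take $\delta$ and $\Lambda$ from Theorem \ref{gap}, and let $L=\lfloor M^2/\delta\rfloor+1$. Then $L,\Lambda\le M^C$. The measure $\mu_t\otimes\mu_t$ has total mass at most $M^2$. Consequently:
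\begin{quote}
$(*)$ At any time, among any $L$ dyadic numbers whose consecutive ratios are at least $\Lambda^2$, at least one is a gap.
\end{quote}
Call a compact interval $I$ \emph{quiet} if $v_K(I)\le\eta$ for all $K$. If $I$ is not quiet, let $K(I)$ be the largest $K$ with $v_K(I)>\eta$. It exists because $\sum_Kv_K(I)^2<\infty$. We draw two conclusions from Theorem \ref{gap}.

First, $K(I)$ is not a gap at any time in $I$. Otherwise we would have $v_{K(I)}(I)\le\eta$.

Second, by $(*)$ one of the numbers $\Lambda^{2i}K(I)$, $1\le i\le L$, is a gap at the left endpoint of $I$. Hence
\[
\sum_{K(I)/\Lambda^2<K\le K(I)}v_K(I)^2\le\Lambda^{2L+2}\eta^2 .
\]
The left side is the integral over $I$ of a nonnegative function of time. We can therefore divide $I$ into at most $\Lambda^{2L+2}$ intervals $I'$ on which the same sum is at most $\eta^2$. Each $I'$ is either quiet or satisfies $K(I')\le K(I)/\Lambda^2$.

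Start from any compact interval, and repeat this subdivision on the intervals that are not quiet. Suppose that we meet $L$ nested intervals $I_1\supset\dots\supset I_L$ of successive generations, none of them quiet. Then at a time $t\in I_L$ none of the numbers $K(I_1),\dots,K(I_L)$ is a gap, which contradicts $(*)$. So the process ends with at most $\Lambda^{(2L+2)L}$ intervals, all quiet. By Lemma \ref{quiet},
\[
\|u\|^4_{L^4_{t,x}(\R\times\R^2)}\le\Lambda^{(2L+2)L}\le\exp(M^C).
\]
Proposition \ref{reduce} completes the proof.
\end{proof}

\begin{proof}[Proof of the assertions in Remark \ref{sharp}]
Fix a nonzero Schwartz function $\phi$, and take data equal to $\phi$ in the components $0$ and $n$ and zero elsewhere. For $s<0$ these data converge in $L^2_xh^s$, as $n\to\infty$, to the datum with the single component $\phi$. By symmetry, for every $n\ne0$ the zeroth component of the solution solves $i\partial_tw+\Delta w=3|w|^2w$ with $w(0)=\phi$. For the limit datum it solves \eqref{nls} instead. These two functions have different time derivatives at $t=0$, so the solution map is discontinuous.

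For the lower bound, solve \eqref{nls} with $u(0)=(M/\pi)^{1/2}e^{-|x|^2/2}$ and $M\ge1$. The energy is $O(M^2)$, so the virial identity gives $\int|x|^2|u|^2\lesssim M+M^2t^2$. Splitting the mass at the optimal radius gives $M^3\lesssim\int|u|^4\int|x|^2|u|^2$. Therefore
\[
\|u\|_{L^4_{t,x}}^4\gtrsim\int_\R\frac{M^3}{M+M^2t^2}\,dt=\pi M^{3/2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{BV} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{359} (2007), 5257--5282; arXiv:1207.2028.
\bibitem{B} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998), no. 5, 253--283.
\bibitem{B2} J. Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. \textbf{12} (1999), 145--171.
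\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.
\bibitem{CGHY} X. Cheng, Z. Guo, G. Hwang and H. Yoon, \emph{Global well-posedness and scattering of the two dimensional cubic focusing nonlinear Schr\"odinger system}, arXiv:2202.10757.
\bibitem{CGYZ} X. Cheng, Z. Guo, K. Yang and L. Zhao, \emph{On scattering for the cubic defocusing nonlinear Schr\"odinger equation on waveguide $\R^2\times\mathbb T$}, arXiv:1705.00954.
\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{62} (2009), 920--968.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004), 987--1014.
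\bibitem{D} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. \textbf{165} (2016), 3435--3516.
\bibitem{GJO} M. Goldman, M. Josien and F. Otto, \emph{New bounds for the inhomogenous Burgers and the Kuramoto--Sivashinsky equations}, Comm. Partial Differential Equations \textbf{40} (2015), 2237--2265.
\bibitem{GP} F. Golse and B. Perthame, \emph{Optimal regularizing effect for scalar conservation laws}, Rev. Mat. Iberoam. \textbf{29} (2013), 1477--1504.
\bibitem{HP} Z. Hani and B. Pausader, \emph{On scattering for the quintic defocusing nonlinear Schr\"odinger equation on $\R\times\mathbb T^2$}, Comm. Pure Appl. Math. \textbf{67} (2014), 1466--1542.
\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi \textbf{11} (2023), e31.
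\bibitem{KTV} R. Killip, T. Tao and M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. \textbf{11} (2009), 1203--1258.
\bibitem{MVV} A. Moyua, A. Vargas and L. Vega, \emph{Restriction theorems and maximal operators related to oscillatory integrals in $\R^3$}, Duke Math. J. \textbf{96} (1999), 547--574.
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 261--290.
\bibitem{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$}, arXiv:2609.24830.
\bibitem{T} T. Tao, \emph{Global well-posedness and scattering for the higher-dimensional energy-critical nonlinear Schr\"odinger equation for radial data}, New York J. Math. \textbf{11} (2005), 57--80.
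\bibitem{W} J. Wang, \emph{A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems}, arXiv:2611.41180.
\bibitem{YZ} K. Yang and L. Zhao, \emph{Global well-posedness and scattering for mass-critical, defocusing, infinite dimensional vector-valued resonant nonlinear Schr\"odinger system}, SIAM J. Math. Anal. \textbf{50} (2018), 1593--1655; arXiv:1704.08976.
\bibitem{YZ2} K. Yang and Z. Zhao, \emph{On scattering asymptotics for the 2D cubic resonant system}, arXiv:2207.01185.
\end{thebibliography}

\end{document}
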